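# Polynomial inverse theorems for the Diamond test and $k$-wise correlations, with new bounds for combinatorial lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an inverse theorem for the Diamond test in the low-acceptance regime. It has polynomial correlation and logarithmic degree, and does not depend on the dimension or the alphabet. We deduce polynomial inverse theorems for all pairwise-connected 3-wise correlations and for all $k$-wise correlations without Abelian embeddings. The previous bounds were doubly exponential and of tower type, respectively. As applications, we show that a subset of $\{0,1,2\}^n$ with no combinatorial line has density at most $\exp(-(\log\log n)^{1/30})$ for large $n$, and that a subset of $\mathbb F_p^n$ with no three-term progression of difference in $\{0,1\}^n\setminus\{0\}$ has density $\exp(-\Omega_p(\sqrt{\log n}))$.

## 1. Introduction

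Let $\Omega=\Omega_1\times\dots\times\Omega_n$ be a product of finite probability spaces. Sample $x,y\in\Omega$ independently, and obtain $x',y'$ by exchanging $x_i$ and $y_i$ on a uniformly random set of coordinates. The *Diamond test* of Dinur and Golubev [DG] accepts a function $F$ with values in an Abelian group if $F(x)+F(y)=F(x')+F(y')$. Direct sums $\sum_iF_i(x_i)$ always pass. Westover, Yu and Zheng [WYZ] proved soundness over $\mathbb F_2$ when the acceptance probability is close to 1, and asked to remove the dependence of their bound on the alphabet.

The analytic form of the test is
$$\operatorname{sw}(f)=\mathbb E\big[f(x)f(y)\overline{f(x')f(y')}\big].$$
This is the fourth power of the *swap norm* of Bhangale, Khot, Liu and Minzer [BKLM1]. They proved an inverse theorem for it that applies when $\operatorname{sw}(f)$ is small. That theorem underlies recent progress on satisfiable constraint satisfaction problems and in additive combinatorics; see the survey [M]. Its bounds are doubly exponential, and [BKLM1] raises the question of whether polynomial bounds hold. We show that they do.

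| Problem | Previous bound | This paper |
|---|---|---|
| Diamond test with advantage $\varepsilon$; pairwise-connected 3-wise correlation $\varepsilon$ | correlation $\exp(-\exp(\varepsilon^{-O(1)}))$, degree $\exp(\varepsilon^{-O(1)})$ [BKLM1] | correlation $\varepsilon^{O(1)}$, degree $O(\log(1/\varepsilon))$ |
| $k$-wise correlation $\varepsilon$, no Abelian embedding | tower of height $k^{O(k)}$ [BKLM2] | correlation $\varepsilon^{O(1)}$, degree $O(\log(1/\varepsilon))$ |
| Density without restricted progressions | $(\log\log\log n)^{-c}$ [BKLM1] | $\exp(-c\sqrt{\log n})$ |
| Density without combinatorial lines in $\{0,1,2\}^n$ | $(\log\log\log\log n)^{-c}$ [BKLM3] | $\exp(-(\log\log n)^{1/30})$ |

### Results

We call $f$ *bounded* if $|f|\le1$. A *phase* is a function $P(x)=\prod_iP_i(x_i)$ with $|P_i|=1$. The noise operator $T_\rho$ resamples each coordinate with probability $1-\rho$, and $\operatorname{Stab}_\rho(f)=\langle f,T_\rho f\rangle$. We write $T=T_{0.9}$ and $\operatorname{Stab}=\operatorname{Stab}_{0.9}$. Degree means Efron–Stein degree.

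**Theorem 1.** For every product space $\Omega$ and every bounded $f:\Omega\to\mathbb C$,
$$\operatorname{sw}(f)^4\ \le\ \max_{P\text{ a phase}}\operatorname{Stab}(f\overline P)\ \le\ \operatorname{sw}(f)^{1/14}.$$

**Corollary 2.** Let $G$ be a finite Abelian group and let $F:\Omega\to G$.

1. Suppose $F$ passes the Diamond test with probability at least $1/|G|+\varepsilon$. Then $|\langle\chi\circ F,LP\rangle|\ge\varepsilon^2/2$ for some nontrivial character $\chi$, some phase $P$, and some $L$ of degree $O(\log(2/\varepsilon))$ with $\|L\|_2=1$.
2. If $G=\mathbb F_2$ and $F$ passes with probability $1-\varepsilon$, then $F$ is $O(\varepsilon)$-close to a direct sum.

The implied constants are absolute.

Part 2 answers the question of [WYZ]. It can also be extracted from the high-acceptance results of [HM] or [BKLM1]; the substance of Theorem 1 is the low-acceptance regime.

Next let $\mu$ be a distribution on a product $\Sigma_1\times\dots\times\Sigma_k$ of finite sets, with fully supported marginals $\mu_j$. Put
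$$\Lambda(f_1,\dots,f_k)=\mathbb E_{\mu^{\otimes n}}\prod_jf_j(x_j).$$
An *Abelian embedding* of $\mu$ consists of maps $\sigma_j$ from $\Sigma_j$ to an Abelian group, not all constant, with $\sum_j\sigma_j(x_j)=0$ on the support of $\mu$. For $k=2$, there is no embedding exactly when the support is a connected bipartite graph.

Call a tuple of unimodular functions $Q_j:\Sigma_j\to\mathbb C$ *exact* if $\prod_jQ_j(x_j)=1$ on the support of $\mu$. A *$\mu$-character* is a phase on $\Sigma_1^n$ each of whose factors is the first member of an exact tuple.

**Theorem 3.** Let $k\ge3$, and suppose that no marginal of $\mu$ on $k-1$ coordinates has an Abelian embedding. There is $c=c(\mu)>0$ such that, for all $n$ and all bounded $f_1,\dots,f_k$,
$$|\Lambda(f_1,\dots,f_k)|\le\max_{\chi\text{ a }\mu\text{-character}}\operatorname{Stab}(f_1\overline\chi)^c.$$
In particular, if $\mu$ has no Abelian embedding, then $|\Lambda(f_1,\dots,f_k)|\le\operatorname{Stab}(f_1)^c$.

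For $k=3$ the hypothesis is exactly pairwise-connectedness.

**Theorem 4.** Let $p$ be an odd prime and let $n$ be large. If $A\subseteq\mathbb F_p^n$ contains no triple $x,x+a,x+2a$ with $a\in\{0,1\}^n\setminus\{0\}$, then $|A|/p^n\le\exp(-c_p\sqrt{\log n})$, where $c_p>0$.

A *combinatorial line* is obtained from a word in $\{0,1,2,*\}^n$ with at least one $*$ by replacing every $*$ by $0$, by $1$, and by $2$.

**Theorem 5.** For large $n$, every $A\subseteq\{0,1,2\}^n$ of density at least $\exp(-(\log\log n)^{1/30})$ contains a combinatorial line.

The qualitative statement is due to Furstenberg and Katznelson [FK], and the first bound to Polymath [P1]. There are line-free sets of density $\exp(-O(\sqrt{\log n}))$ [P2], so a gap remains. We have not optimized the exponent $1/30$.

### Methods and credit

The quantity $\operatorname{sw}$ is the acceptance probability of the Harrow–Montanaro product test [HM]. Induction using Schmidt decompositions was applied in its high-acceptance regime in [SW] and [BKLM1]. Our main new step is to run such an induction on the *inverse* of a smoothed density operator (Proposition 6).

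The induction on $k$ in Theorem 3 follows the plan of [BKLM2]. A short interpolation argument (Lemma 7) replaces the restriction inverse theorem.

The applications use the minimax method behind dense model theorems [G, RTTV]. Theorem 4 treats many phases at once, as Heath-Brown and Szemerédi did for Roth's theorem. Theorem 5 uses insensitive sets as in [P1, BKLM3], and the sifting and positivity methods of [KM, KLM, JLLOS]. We prove all the statements that we need from these methods.

## 2. Preliminaries

We write $J\sim\rho$ for a random set containing each coordinate independently with probability $\rho$, and we identify sets with their indicator functions. Recall that
$$\operatorname{Stab}_\rho(f)=\sum_t\rho^t\|f^{=t}\|_2^2=\mathbb E_{J\sim1-\rho}\,\mathbb E_{x_{\bar J}}|\mathbb E_{x_J}f|^2. \tag{1}$$
By Jensen's inequality, for each $\rho\in(0,1)$ there is $c>0$ such that
$$\operatorname{Stab}_\rho(f)\le\operatorname{Stab}(f)^c\quad\text{whenever }\|f\|_2\le1. \tag{2}$$
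The Efron–Stein decomposition also gives
$$\mathbb E_{R\sim\rho}\|f-\mathbb E_{x_R}f\|_2^2\le\rho\sum_tt\|f^{=t}\|_2^2. \tag{3}$$

**Planting.** Take a uniform point of $\Sigma^n$ and, independently of it, overwrite a random set $B$ of coordinates with random symbols. The density $D$ of the resulting point satisfies
$$\|D\|_2^2\le\mathbb E\,|\Sigma|^{|B\cap B'|}, \tag{4}$$
where $B'$ is an independent copy of $B$. This follows by expanding the square. If $B$ lies in a uniformly random $t$-subset of a fixed $d$-set, the right side is at most $(1+|\Sigma|t/d)^t$. The point is then within total variation distance $O_{|\Sigma|}(t/\sqrt d)$ of uniform.

## 3. The inverse theorem for the swap norm

Let $H=H_1\otimes\dots\otimes H_n$ be a tensor product of finite-dimensional complex Hilbert spaces. Let $\Pi_i$ be the projection onto the symmetric tensors in $H_i\otimes H_i$, and let $\Pi=\bigotimes_i\Pi_i$. Define
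$$v\circ w=\Pi(v\otimes w)=w\circ v,\qquad\operatorname{sw}(v)=\|v\circ v\|^2.$$
For $H_i=L^2(\Omega_i)$ this agrees with the earlier definition.

For an operator $\rho$ on $H$, let $\rho_S$ be its partial trace onto the factors in $S$. The projection $\Pi$ is the average of the swaps of all sets $S\subseteq[n]$. Hence Cauchy–Schwarz gives
$$\|v\circ w\|^2=\mathbb E_S\operatorname{Tr}\big[(vv^*)_S(ww^*)_S\big]\le\sqrt{\operatorname{sw}(v)\operatorname{sw}(w)}. \tag{5}$$

For a unit vector $\phi$ and $\theta>0$, put $M_{\phi,\theta}=\phi\phi^*+\theta(I-\phi\phi^*)$. Its inverse is $M_{\phi,1/\theta}$. For nonzero $\rho\succeq0$, define
$$L_\rho=\mathbb E_S[\rho_S\otimes I_{\bar S}],\qquad\Gamma(\rho)=\max_{\phi_1,\dots,\phi_n}\operatorname{Tr}\Big[\rho\bigotimes_iM_{\phi_i,4/5}\Big].$$
Then $\langle v,L_\rho v\rangle=\operatorname{Tr}[\Pi(\rho\otimes vv^*)]$. The term $S=\emptyset$ shows that $L_\rho$ is positive definite.

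**Proposition 6.** For every nonzero $\rho\succeq0$ and every $v\in H$,
$$\operatorname{sw}(v)\le\Gamma(\rho)\,\|v\|^2\,\langle v,L_\rho^{-1}v\rangle.$$

*Proof.* We use induction on $n$. For $n=0$, both sides equal $|v|^4$.

Let $n\ge1$ and $\|v\|=1$. Take a Schmidt decomposition $v=\sum_je_j\otimes v_j$. Here $(e_j)$ is an orthonormal basis of $H_1$, the $v_j$ are orthogonal, and the numbers $\lambda_j=\|v_j\|^2$ are nonincreasing with sum 1.

We first claim that
$$\Pi_1\preceq M_{e_1,4/5}\otimes M_{e_1,4/3}. \tag{6}$$
Both operators preserve the following mutually orthogonal subspaces.

- On $e_1\otimes e_1$, both are the identity.
- On the span of the $e_j\otimes e_k$ with $j,k>1$, the right side is $\frac{16}{15}I$.
- On the span of $e_1\otimes e_j$ and $e_j\otimes e_1$, the claim reads $\frac12|a+b|^2\le\frac43|a|^2+\frac45|b|^2$. This is Cauchy–Schwarz, because $\frac34+\frac54=2$.

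Let $\rho'=\operatorname{Tr}_{H_1}[(M_{e_1,4/5}\otimes I)\rho]$. This operator is nonzero and positive semidefinite, and $\Gamma(\rho')\le\Gamma(\rho)$. Tensoring (6) with $\Pi_2\otimes\dots\otimes\Pi_n$ gives $L_\rho\preceq M_{e_1,4/3}\otimes L_{\rho'}$. Inversion reverses the order, so
$$L_\rho^{-1}\succeq M_{e_1,3/4}\otimes L_{\rho'}^{-1}. \tag{7}$$
Put $Q(r)=\Gamma(\rho)\langle r,L_{\rho'}^{-1}r\rangle$. By induction, $\operatorname{sw}(r)\le\|r\|^2Q(r)$ for all $r$.

Since $v_j\circ v_k=v_k\circ v_j$, we have $v\circ v=\sum_{j,k}e_j\otimes e_k\otimes(v_j\circ v_k)$. Thus $\operatorname{sw}(v)=\sum_{j,k}\|v_j\circ v_k\|^2$.

Let $r=\sum_j\omega_jv_j$, with the $\omega_j$ independent and uniform on the unit circle. Then $\|r\|=1$ and $\mathbb EQ(r)=\sum_jQ(v_j)$. Moreover,
$$\mathbb E\operatorname{sw}(r)=\sum_j\operatorname{sw}(v_j)+4\sum_{j<k}\|v_j\circ v_k\|^2=2\operatorname{sw}(v)-\sum_j\operatorname{sw}(v_j).$$
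As $\lambda_j\le1/2$ for $j>1$, it follows that
$$\operatorname{sw}(v)\le\sum_j\frac{1+\lambda_j}2Q(v_j)\le Q(v_1)+\frac34\sum_{j>1}Q(v_j).$$
By (7), this is at most $\Gamma(\rho)\langle v,L_\rho^{-1}v\rangle$. ∎

For positive definite $M$, we have $ww^*\preceq\langle w,M^{-1}w\rangle M$. Writing $w^\perp$ for the component of $w$ orthogonal to $\phi$, this gives
$$ww^*\preceq\big(\|w\|^2+(1/\theta-1)\|w^\perp\|^2\big)M_{\phi,\theta}. \tag{8}$$

**Proof of Theorem 1.** We may assume $f\ne0$, so that $s=\operatorname{sw}(f)>0$. Take $\rho=ff^*$. Let $\lambda$ be the top eigenvalue of $L_\rho$, with unit eigenvector $v$. Then $\lambda\ge\langle f,L_\rho f\rangle=s$. By (5) and Proposition 6,
$$\lambda^2\le s\operatorname{sw}(v)\le s\,\Gamma(\rho)/\lambda.$$
Hence $\Gamma(\rho)\ge s^2$.

Let the $\phi_i$ attain $\Gamma(\rho)$. Choose unimodular $P_i$ with $\phi_i=|\phi_i|P_i$, and put $\sigma_i=1-\|\phi_i\|_1^2=1-|\langle\phi_i,P_i\rangle|^2$. Since $f$ is bounded,
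$$s^2\le\Gamma(\rho)=\mathbb E_{J\sim1/5}\mathbb E_{x_{\bar J}}\Big|\mathbb E_{x_J}f\prod_{i\in J}\overline{\phi_i}\Big|^2\le\prod_i(1-\sigma_i/5).$$
In particular, $\prod_i(1+\sigma_i/5)\le s^{-2}$.

By (8), $\phi_i\phi_i^*\preceq(1+\sigma_i)M_{P_i,1/2}$. Therefore
$$M_{\phi_i,4/5}\preceq\tfrac45I+\tfrac{1+\sigma_i}5M_{P_i,1/2}\preceq(1+\sigma_i/5)M_{P_i,0.9}.$$
Tensoring gives $s^2\le s^{-2}\operatorname{Stab}(f\overline P)$, which is the lower bound.

For the upper bound, note that $0.9^7<1/2$. For every phase $P$, Jensen's inequality and (5) give
$$\operatorname{Stab}(f\overline P)^7\le\operatorname{Stab}_{1/2}(f\overline P)=\|f\circ P\|^2\le s^{1/2}.\qquad∎$$

**Proof of Corollary 2.** The acceptance probability is the average of $\operatorname{sw}(\chi\circ F)$ over all characters $\chi$.

In part 1, some nontrivial $\chi$ gives $f=\chi\circ F$ with $\operatorname{sw}(f)\ge\varepsilon$. By Theorem 1 and (1), some $f\overline P$ has weight at least $\varepsilon^4/2$ on degrees $O(\log(2/\varepsilon))$. Take $L$ to be its normalized projection onto these degrees.

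In part 2, let $f=(-1)^F$. For some phase $P$,
$$1-8\varepsilon\le\operatorname{Stab}(f\overline P)\le0.9+0.1|\langle f,P\rangle|^2.$$
After rotating $P$, we have $\|f-P\|_2^2=O(\varepsilon)$, and hence $|\mathbb EP^2|\ge1-O(\varepsilon)$. Write $P=z\prod_iP_i$ with $|z|=1$ and $\mathbb EP_i^2\ge0$. Let $s_i\in\{\pm1\}$ be the sign of $\operatorname{Re}P_i$. Since $|\cos t|\ge\cos2t$, we have $|\langle P_i,s_i\rangle|\ge\mathbb EP_i^2$. Thus $|\langle P,\prod_is_i\rangle|\ge1-O(\varepsilon)$.

The triangle inequality in $L^2$ now gives $|\langle f,\prod_is_i\rangle|\ge1-O(\varepsilon)$. Both of $\pm\prod_is_i$ encode direct sums. ∎

## 4. Correlations of arity $k$

Fix a finite probability space $\Sigma$ and a bounded $f$ on $\Sigma^n$. Place each coordinate independently in $A$, $B$ or $C$ with probabilities $a$, $b$ and $1-a-b$. Define
$$q_f(a,b)=\mathbb E\,f(x_A,x_B,x_C)\overline{f(x'_A,x_B,x_C)}\,\overline{f(x_A,x'_B,x_C)}f(x'_A,x'_B,x_C),$$
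where $x,x'$ are independent. Then $q_f$ is symmetric, takes values in $[0,1]$, and satisfies $q_f(\frac12,\frac12)=\operatorname{sw}(f)$.

**Lemma 7.** If $0<a\le1/2$ and $0<b\le1-a$, then $q_f(a,b)\le\operatorname{sw}(f)^c$ for some $c=c(\Sigma,a,b)>0$.

*Proof.* For $\eta\in[0,1]$, consider the Hermitian form on functions $F:\Sigma^2\to\mathbb C$ given by
$$Q_\eta(F)=a\,\mathbb E|F(x,x')|^2+(1-a)\big(\eta\,\mathbb E|F(x,x)|^2+(1-\eta)|\mathbb EF(x,x)|^2\big).$$
For $F(x,x')=f(x)\overline{f(x')}$, expanding the tensor power gives
$$Q_\eta^{\otimes n}(F)=q_f\big(a,(1-a)(1-\eta)\big).$$
We have $Q_\eta=(1-\eta)Q_0+\eta Q_1$ and $0\prec Q_0\preceq Q_1$. Choose a basis in which $Q_0$ is the identity and $Q_1$ is diagonal, with entries $r_j\ge1$.

For fixed $\eta<1$, there is $c>0$ such that $1-\eta+\eta r_j\le r_j^{1-c}$ for each of the finitely many $j$. Hölder's inequality in the tensor basis gives
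$$Q_\eta^{\otimes n}(F)\le Q_0^{\otimes n}(F)^c\,Q_1^{\otimes n}(F)^{1-c}\le Q_{\eta'}^{\otimes n}(F)^c$$
for every $\eta'\in[0,1]$. Hence $q_f(a,b)\le q_f(a,\frac12)^c=q_f(\frac12,a)^c$. The same argument bounds $q_f(\frac12,a)$ by a positive power of $q_f(\frac12,\frac12)$. ∎

**Proof of Theorem 3.** Constants depend only on $\mu$ and may change from line to line.

For $k=2$ and connected $\mu$, the conditional expectation operator has second singular value less than 1. Thus $|\Lambda|^2\le\operatorname{Stab}_\eta(f_1)$ for some $\eta<1$, and (2) gives the last assertion of the theorem in this case.

For $k\ge3$, the last assertion follows from the first. Indeed, if $\mu$ has no embedding, then its marginals have none and all $\mu$-characters are constant. We may therefore assume the last assertion for arity $k-1$ and prove the first for arity $k$.

*Step 1: control by the swap norm.* We show that
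$$|\Lambda(f_1,\dots,f_k)|\le\operatorname{sw}(f_j)^c\quad\text{for every }j. \tag{9}$$
By symmetry, take $j=1$. Let $\mu'$ be the marginal on the first $k-1$ coordinates. Let $\xi$ be the law of two samples from $\mu'$ that are conditionally independent given $x_k$. By Cauchy–Schwarz,
$$|\Lambda|^2\le\mathbb E_{\xi^{\otimes n}}\prod_{j<k}f_j(x_j)\overline{f_j(x_j')}.$$
For a small $t>0$, write $\xi=t\operatorname{diag}(\mu')+(1-t)\xi'$, where $\xi'$ has the same support as $\xi$. Choose $J\sim t$ and fix the coordinates outside $J$ according to $\xi'$. What remains is a $\mu'$-correlation of the bounded functions
$$h_j(y)=f_j(y,x_j)\overline{f_j(y,x_j')},\qquad y\in\Sigma_j^J.$$
By induction and Jensen's inequality, $|\Lambda|^C\le\mathbb E\operatorname{Stab}(h_1)$. By (1), with $a=t/10$,
$$\mathbb E\operatorname{Stab}(h_1)=\mathbb E_{A\sim a}\,\mathbb E_{(x,x')\sim\omega^{\bar A}}\Big|\mathbb E_{y\sim\mu_1^A}f_1(y,x)\overline{f_1(y,x')}\Big|^2.$$
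Here $\omega=(\xi_1-a\operatorname{diag}(\mu_1))/(1-a)$, and $\xi_1$ is the marginal of $\xi$ on $(x_1,x_1')$.

The distribution $\omega$ is symmetric and has marginals $\mu_1$. Its support contains the diagonal. The support is also connected, because the $(1,k)$ marginal of $\mu$ is connected. So the nontrivial eigenvalues of its Markov operator have absolute value at most some $\eta<1$. Expanding the square, we obtain
$$\mathbb E\operatorname{Stab}(h_1)\le\mathbb E_{A,y,y'}\operatorname{Stab}_\eta\big(f_1(y,\cdot)\overline{f_1(y',\cdot)}\big)=q_{f_1}\big(a,(1-a)(1-\eta)\big).$$
Lemma 7 now gives (9).

*Step 2: making $f_2,\dots,f_k$ structured.* Let $\varepsilon=|\Lambda|$, fix $j\ge2$, and put $D(x)=\mathbb E[\prod_{i\ne j}f_i(x_i)\mid x_j=x]$. Replacing $f_j$ by $\overline D$ gives correlation $\|D\|_2^2\ge\varepsilon^2$. By (9) and Theorem 1, there is a phase $P_j$ such that $g_j=\overline{DP_j}$ satisfies
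$$\mathbb E[D\,P_j\,Tg_j]=\operatorname{Stab}(g_j)\ge\varepsilon^C.$$
So we may replace $f_j$ by the bounded function $P_jTg_j$ at polynomial cost. Doing this for $j=2,\dots,k$ in turn gives
$$|\Lambda(f_1,P_2Tg_2,\dots,P_kTg_k)|\ge\varepsilon^C.$$

Expand the $k-1$ noise operators. Let $J$ be the set of coordinates resampled by all of them, so that $J\sim p$ with $p=10^{1-k}$. Condition on the noise and on the sample from $\mu^{\bar J}$. The factors $g_j$ then become constants. Define
$$\overline{w_i(x)}=\mathbb E_\mu\Big[\prod_{j\ge2}P_{j,i}(x_j)\ \Big|\ x_1=x\Big].$$
By Cauchy–Schwarz,
$$\varepsilon^{2C}\le\mathbb E_J\mathbb E_{x_{\bar J}}\Big|\mathbb E_{x_J}f_1\prod_{i\in J}\overline{w_i}\Big|^2=\Big\langle f_1,\bigotimes_i\big((1-p)I+p\,w_iw_i^*\big)f_1\Big\rangle. \tag{10}$$

*Step 3: rounding to exact tuples.* Fix $i$. Write $w=w_i=|w|P_{1,i}$ with $P_{1,i}$ unimodular, and put $\sigma=1-\|w\|_2^2$. Since $|w|\le1$,
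$$\|w-P_{1,i}\|_2^2\le\sigma,\qquad\mathbb E_\mu\Big|\prod_jP_{j,i}-1\Big|^2=2-2\|w\|_1\le2\sigma.$$
The map $(Q_j)_j\mapsto(\prod_jQ_j(x_j))_{x\in\operatorname{supp}\mu}$ is a homomorphism of tori, and its kernel is the group of exact tuples. It induces a smooth embedding of the compact quotient, which is therefore bi-Lipschitz. Hence $(P_{j,i})_j$ is within $O(\sqrt\sigma)$ of an exact tuple.

Let $\chi_i$ be the first member of that tuple, so that $\|w-\chi_i\|_2^2\le C'\sigma$. With $1/\theta=1+1/C'$, inequality (8) gives $ww^*\preceq M_{\chi_i,\theta}$. Thus (10) is at most $\operatorname{Stab}_{1-p+p\theta}(f_1\overline\chi)$, where $\chi=\prod_i\chi_i$. Apply (2). ∎

## 5. Restricted progressions

Both applications use the following consequence of Theorem 1.

**Lemma 8.** Let $\mathcal K$ be a nonempty compact convex set of bounded real functions on $\Omega$. Suppose that $\operatorname{sw}(h)\ge\gamma$ for all $h\in\mathcal K$, and that $\gamma^8n\ge1000$. Put $K=\lceil4\gamma^{-8}\rceil$. Then there are a set $R$ of at least $\gamma^8n/128$ coordinates and a function
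$$u=\operatorname{Re}\frac1K\sum_{t=1}^KP_tg_t$$
with $\mathbb E[hu]\ge\gamma^4/4$ for all $h\in\mathcal K$. Here the $P_t$ are phases, and the $g_t$ are bounded and do not depend on the coordinates in $R$.

*Proof.* By Theorem 1, each $h\in\mathcal K$ has inner product at least $\gamma^4$ with some $\operatorname{Re}(P\,Tg)$, where $g=h\overline P$ is bounded. By the minimax theorem, one convex combination of such functions works for all $h$. Sampling $K$ terms approximates this combination to within $\gamma^4/2$ in $L^2$.

Choose $R\sim\rho=\gamma^8/64$. We have $t\cdot0.81^t<2$ for all $t$. By (3), replacing each $Tg$ by $\mathbb E_{x_R}Tg$ therefore causes an expected squared $L^2$ error of at most $2\rho$. By the inequalities of Markov and Chebyshev, some $R$ of size at least $\rho n/2$ gives error at most $2\sqrt\rho=\gamma^4/4$. ∎

In the rest of this section, constants depend on $p$.

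**Lemma 9.** Given $K$ phases on $\mathbb F_p^n$, there is $b=O((K\log n)^2)$ with the following property. For any $b$ coordinates, at least a $1/(12p^4)$ fraction of $\mathbb F_p^b$ is covered by disjoint lines $\{x+t1_B:t\in\mathbb F_p\}$, with $B\ne\emptyset$, along which every phase varies by $O(n^{-2})$.

*Proof.* Record the arguments of the phases at coordinate $l$ as $\theta_l\in(\mathbb R/\mathbb Z)^{K\times p}$, and put $\Theta_B=\sum_{l\in B}\theta_l$. Divide this torus into $N=n^{2Kp}$ cubes of side $n^{-2}$. Let $r=\lceil\log_2N\rceil+1$, $M=p^{p^2}r$ and $b=rM$.

Arrange the coordinates in $r$ rows of length $M$. Colour each transversal $U$ of the rows by the cube containing $\Theta_U$. The sunflower lemma [ER] says that any family of more than $r!(p-1)^r$ sets of size $r$ contains $p$ sets whose pairwise intersections all coincide. Since $Nr!(p-1)^r\le M^r/2$, we can greedily partition at least half of the transversals into such monochromatic sunflowers.

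Choose one of them, $(U_s)_{s\in\mathbb F_p}$, uniformly. Let $B_s$ be $U_s$ minus the common intersection, and let $B=\bigcup_sB_s$. The $B_s$ are disjoint and nonempty, and $\Theta_{B_s}=\Theta_{B_0}+O(n^{-2})$. Let $x$ equal $s$ on $B_s$ and be uniform off $B$. At the point $x+t1_B$, the coordinates in $B$ contribute
$$\sum_s\Theta_{B_s}(s+t)=\sum_s\Theta_{B_0}(s)+O(n^{-2})$$
to the arguments. So the phases vary by $O(n^{-2})$ along this line.

The law of each $U_s$ is at most $2p$ times the uniform law on transversals. By (4) and Hölder's inequality, the density of each point $x+t1_B$ has squared $L^2$ norm at most
$$\mathbb E\prod_{s,s'}p^{|U_s\cap U'_{s'}|}\le4p^2(1+p^{p^2}/M)^r<12p^2.$$
A set of density at most $1/(12p^4)$ thus contains each of the $p$ points with probability less than $1/p$. Some suitable line avoids it. Hence a maximal disjoint family of suitable lines covers the required fraction. ∎

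**Proof of Theorem 4.** A *block subspace* is a translate of the span of $1_{B_1},\dots,1_{B_d}$, where the $B_i$ are disjoint and nonempty. Restricting $A$ to a block subspace preserves the hypothesis.

Let $A$ have density $\alpha>0$, let $C$ be a large constant, and put $d=n(\alpha/2)^C/\log^2n$. We claim that if $d\ge(2/\alpha)^C$, then $A$ has density greater than $1.1\alpha$ on some block subspace of dimension at least $d$. Suppose not.

Let $\mu$ be uniform on the triples $(x,x+a,x+2a)$ with $x\in\mathbb F_p$ and $a\in\{0,1\}$. It is pairwise-connected and has uniform marginals. Also $\Lambda(A,A,A)=\alpha2^{-n}\le0.1\alpha^3$.

Put $\beta=\min(1,1.1\alpha)$. If $0\le g\le\beta$ and $\mathbb Eg\ge0.99\alpha$, then the union bound gives
$$\Lambda(g,g,g)\ge\beta^3(3\mathbb Eg/\beta-2)\ge0.7\alpha^3.$$
By telescoping and (9), every such $g$ satisfies $\operatorname{sw}(A-g)\ge\gamma$, where $\gamma=(\alpha/2)^{O(1)}$. Apply Lemma 8 to the set of these functions $A-g$, obtaining $u$ and $R$.

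Take $\lfloor|R|/b\rfloor$ disjoint groups of $b$ coordinates in $R$. Partition each corresponding $\mathbb F_p^b$ into the lines of Lemma 9 and singletons, and partition all other coordinates into singletons. The product partition consists of block subspaces, on each of which $u$ varies by $O(1/n)$.

The dimension of the cell containing a random point is a sum of independent indicators. Its mean is $\Omega(|R|/b)\ge2d$, provided $C$ is large. So the cells of dimension less than $d$ have total measure $O(1/d)$.

Let $g$ be zero on those cells, and let it equal the density of $A$ on each other cell. Then $0\le g\le\beta$ and $\mathbb Eg\ge0.99\alpha$. But $\mathbb E[(A-g)u]=O(1/d)<\gamma^4/4$, a contradiction. This proves the claim.

The claim can be iterated only $O(\log(2/\alpha))$ times. Therefore
$$\log n=O\big(\log(2/\alpha)\,(\log(2/\alpha)+\log\log n)\big),$$
which proves the theorem. ∎

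## 6. A triangle lemma

The next lemma is a version of the counting arguments of [KLM, JLLOS] for graphs with a very quasirandom majorant.

**Lemma 10.** There is $\varepsilon>0$ such that the following holds for large $\ell$. Suppose that each pair among three finite probability spaces carries two functions $g,\nu$ of two variables. Assume that, for all $[0,1]$-valued functions $a$ and $b$ of the first and second variable,

- **(G1)** $0\le g\le e^\ell\nu$ and $\nu\le e^{\ell^9}$;
- **(G2)** $|\mathbb E[(\nu-1)ab]|\le e^{-\ell^{16}}$;
- **(G3)** $\mathbb Eg\ge1-\varepsilon^2$;
- **(G4)** $\mathbb E[gab]\le(1+\varepsilon^2)\,\mathbb Ea\,\mathbb Eb+e^{-\ell^7}$.

Then the product of the three functions $g$ has expectation at least $1/2$.

*Proof.* Call the three functions $f(x,y)$, $g(x,z)$ and $h(y,z)$. Take $1/\varepsilon$ to be a large integer. Let $k$ be the least even integer with $k\ge\ell$, and let $q=k/\varepsilon$. Constants in $O(\varepsilon)$ are absolute, while constants multiplying powers of $\ell$ may depend on $\varepsilon$. We write $|U|$ for the measure of $U$.

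We use (G2) through the following *deletion rule*. Suppose an average contains a factor $\nu(x,z)$, and no other factor involves both $x$ and $z$. If the product of the other factors is bounded by $e^{O(\ell^{10})}$, then deleting $\nu(x,z)$ changes the average by at most $e^{-\ell^{15}}$.

*Step 1: codegrees.* Let $c(x,x')=\mathbb E_zg(x,z)g(x',z)$. We show that
$$\|c\|_q\le1+O(\varepsilon). \tag{11}$$
By (G1) and deletion, $\mathbb Ec^{2q}\le2e^{4\ell q}$. By Cauchy–Schwarz, it suffices to show that $S=\{c>1+20\varepsilon\}$ has measure less than $\sigma=e^{-4\ell q}$. Suppose not.

Put $\lambda=\varepsilon/(q^2\log(1/\sigma))$. Choose a rectangle $U\times U'$ maximizing $s\cdot(|U||U'|)^\lambda$, where $s$ is the density of $S$ in the rectangle. Then $s\ge\sigma$ and $|U||U'|\ge\sigma^{1/\lambda}=e^{-O(\ell^6)}$. By maximality, a subrectangle of relative measure $w$ meets $S$ in relative measure at most $sw^{1-\lambda}$.

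Let $t$ be the homomorphism density of $K_{q,q}$ in $S$, relative to $U\times U'$. Add the edges of $K_{q,q}$ one at a time, and let $t_j$ be the density after $j$ edges. With all other vertices fixed, the earlier edges confine the endpoints of the next edge to a subrectangle. Concavity therefore gives $t_{j+1}\le s\,t_j^{1-\lambda}$. It follows that
$$t^{1/q^2}\le s^{1-\lambda q^2}\le e^\varepsilon s.$$
Let $t(z)$ be the same density with each vertex $x$ weighted by $\nu(x,z)$. Deletion gives $(\mathbb E_zt(z))^{1/q^2}\le e^{2\varepsilon}s$.

For any two finite measures and nonnegative $H,u,u'$, two applications of Hölder's inequality give
$$\iint H\,u\,u'\le\Big(\int\prod_{i,j\le q}H(x_i,x'_j)\Big)^{1/q^2}\|u\|_{q/(q-1)}\|u'\|_{q/(q-1)}.$$
Apply this to the probability measures on $U$ and $U'$ weighted by $\nu(\cdot,z)$, with $H=1_S$ and with $u,u'$ equal to $g(\cdot,z)/\nu(\cdot,z)\le e^\ell$. Write $d_U(z)=\mathbb E_{x\in U}g(x,z)$. Averaging over $z$ and using Hölder's inequality again gives
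$$\mathbb E_{U\times U'}[1_Sc]\le e^{2\ell/q}\,(\mathbb E_zt(z))^{1/q^2}\,(\mathbb E_zd_Ud_{U'})^{1-1/q}.$$
By (G4), the set $\{d_U>1+2\varepsilon\}$ has measure at most $e^{-\ell^7/2}$. By deletion, $\mathbb Ed_U^4\le2e^{4\ell}$. Hence $\mathbb Ed_U^2\le e^{5\varepsilon}$, and the same holds for $U'$. We obtain $(1+20\varepsilon)s\le e^{9\varepsilon}s$, a contradiction. This proves (11).

*Step 2: positivity.* Let $d_g(x)=\mathbb E_zg(x,z)$ and $X=\{x:|d_g(x)-1|\le\varepsilon\}$. By (G4), the set $\{d_g>1+\varepsilon\}$ has measure $o(1)$. By (G3) and (G4), the set $\{d_g<1-\varepsilon\}$ has measure at most $2\varepsilon+o(1)$. So $|X|\ge1-3\varepsilon$.

Put $\tilde g=1_X(g-d_g)$ and $\tilde c_g(x,x')=\mathbb E_z\tilde g(x,z)\tilde g(x',z)$. On $X\times X$ we have $|1+\tilde c_g|\le c+3\varepsilon$, and elsewhere $\tilde c_g=0$. Thus $\|1+\tilde c_g\|_q\le1+O(\varepsilon)$.

Every moment $\mathbb E\tilde c_g^{\,j}=\mathbb E_{z_1,\dots,z_j}(\mathbb E_x\prod_i\tilde g(x,z_i))^2$ is nonnegative. Hence
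$$\varepsilon^{-k}\,\mathbb E\tilde c_g^{\,k}\le\binom qk\mathbb E\tilde c_g^{\,k}\le\mathbb E(1+\tilde c_g)^q\le(1+O(\varepsilon))^{k/\varepsilon}.$$
So $\|\tilde c_g\|_k=O(\varepsilon)$. Define $d_h$, $Y$, $\tilde h$ and $\tilde c_h$ in the same way.

*Step 3: counting.* Let $D(x,y)=\mathbb E_z\tilde g(x,z)\tilde h(y,z)$. Expanding $D^k$ and applying Cauchy–Schwarz in $z_1,\dots,z_k$ gives
$$\mathbb ED^k\le(\mathbb E\tilde c_g^{\,k}\,\mathbb E\tilde c_h^{\,k})^{1/2}\le O(\varepsilon)^k.$$
By (G1) and deletion, $\mathbb E[fD^k]\le e^\ell O(\varepsilon)^k$. Since $\mathbb Ef\le2$ and $k\ge\ell$, Hölder's inequality gives $\mathbb E[f|D|]=O(\varepsilon)$.

By (G3) and (G4), $\mathbb E[f1_X1_Y]\ge1-O(\varepsilon)$. Therefore
$$\mathbb E[fgh]\ge\mathbb E[f1_X1_Yd_gd_h]+\mathbb E[fD]\ge1-O(\varepsilon).\qquad∎$$

## 7. Combinatorial lines

We now prove Theorem 5. Set
$$\ell=(\log\log n)^{1/30},\quad\kappa=\ell^{-8},\quad\eta=\ell^{-9},\quad\gamma=e^{-\ell^{17}},\quad\tau=e^{-\ell^{18}}.$$
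The set $A$ has density at least $e^{-\ell}$. All asymptotics are as $\ell\to\infty$.

A *subspace* of dimension $d$ is specified by $d$ disjoint nonempty wildcard sets, together with fixed symbols elsewhere. Its points are constant on each wildcard set. We identify it with $\{0,1,2\}^d$; its lines are lines of the ambient cube. We write $\mathbb E_W$ for the uniform average over a subspace $W$.

An *$i$-function* is a function that depends only on the set of positions of the symbol $i$. Restrictions of $i$-functions to subspaces are $i$-functions. When applying $\operatorname{sw}$ to an $i$-function, we view it as a function on $\{0,1\}^d$ with the $1/3$-biased measure.

### 7.1 An extremal configuration

A *configuration* is a subspace $V$ with $i$-functions $\phi_i:V\to[0,1]$ for $i=0,1,2$. Put
$$\phi=\phi_0\phi_1\phi_2,\qquad\delta=\mathbb E_V\phi,\qquad\delta_i=\mathbb E_V\phi_i,\qquad\beta\delta=\mathbb E_V[A\phi].$$
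Its *score* is $\beta\delta^{4\kappa}(\delta_0\delta_1\delta_2)^{-\kappa}$, or $0$ if $\delta=0$. Since $\delta_i\ge\delta$, the score is at most $\beta\delta^\kappa\le1$, and it is continuous in the $\phi_i$.

Let $S_j$ be the maximum score among configurations of dimension at least $n^{\tau^j}$. Then $e^{-\ell}\le S_0\le S_1\le\dots\le1$. Hence $S_{j+1}\le(1+\eta)S_j$ for some $j\le2\ell^{10}$. Fix a configuration attaining this $S_j$, and let $m=\dim V$. We have
$$\beta\ge e^{-\ell},\qquad\delta_i\ge\delta\ge e^{-\ell^9},\qquad\log m\ge\tau^{-2}.$$

Call $W\subseteq V$ *large* if $\dim W\ge m^\tau$. Let $W$ be large, let $\psi_i:W\to[0,1]$ be $i$-functions, and put $\psi=\psi_0\psi_1\psi_2$. Extremality says that
$$\frac{\mathbb E_W[A\psi]}{\beta\delta}\le(1+\eta)\Big(\frac{\mathbb E_W\psi}\delta\Big)^{1-4\kappa}\prod_{i=0}^2\Big(\frac{\mathbb E_W\psi_i}{\delta_i}\Big)^\kappa. \tag{12}$$
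The exponents sum to less than 1. By Hölder's inequality, (12) remains true if every $\mathbb E_W$ is also averaged over a random choice of $(W,\psi_0,\psi_1,\psi_2)$.

A *sampler* is a random subspace $W\subseteq V$ that is large with probability $1-O(\tau)$, and whose uniformly random point is within total variation distance $O(\tau)$ of uniform on $V$. An unadorned $\mathbb E$ averages over all randomness, including this point.

**Lemma 11.** Let $W$ be a sampler. In (b) and (c), the functions may be random jointly with $W$.

**(a)** $\mathbb E|\mathbb E_W\phi_i-\delta_i|=o(\delta_i)$ and $\mathbb E|\mathbb E_W[A\phi]-\beta\delta|=o(\beta\delta)$.

**(b)** Put $\beta'=(1+20/\ell)\beta$. For $i$-functions $0\le\psi_i\le\phi_i$ on $W$,
$$\mathbb E[(A-\beta')\psi]\le O(e^{-3\ell^7})\beta\delta.$$

**(c)** If $0\le\xi\le\phi_0$ is a $0$-function on $W$ with $\mathbb E\xi=o(\delta_0)$, then $\mathbb E[\xi\phi_1\phi_2]=o(\delta)$ and $\mathbb E[A\xi\phi_1\phi_2]=o(\beta\delta)$. The same holds with the symbols permuted.

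*Proof.* Condition on $W$ being large. This changes expectations by $O(\tau)$, which is negligible in all the estimates.

(a) Put $r=\mathbb E_W[A\phi]/(\beta\delta)$, $w=\mathbb E_W\phi/\delta$, $a_i=\mathbb E_W\phi_i/\delta_i$ for $i\le2$, and $a_3=1$. Each has mean $1+O(\eta)$. By (12) and the weighted AM–GM inequality,
$$\frac r{1+\eta}\le(1-8\kappa)w+2\kappa\sum_{i=0}^3\sqrt{wa_i}=(1-4\kappa)w+\kappa\sum_{i=0}^3a_i-\kappa\sum_{i=0}^3(\sqrt w-\sqrt{a_i})^2.$$
Taking expectations gives $\mathbb E(\sqrt w-\sqrt{a_i})^2=O(\eta/\kappa)=o(1)$ for each $i$. So $w$ and all the $a_i$ are within $o(1)$ of 1 in $L^1$. The displayed inequality then gives $\mathbb E(r-1)_+=o(1)$, and hence $\mathbb E|r-1|=o(1)$.

(b) Put $w=\mathbb E\psi/\delta$. The averaged form of (12) gives $\mathbb E[A\psi]\le(1+O(\eta))\beta\delta w^{1-4\kappa}$. If $w\ge e^{-4\ell^7}$, then $w^{-4\kappa}\le e^{16/\ell}$. Otherwise $w^{1-4\kappa}\le e^{-3\ell^7}$.

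(c) Put $a=\mathbb E\xi/\delta_0$, $w=\mathbb E[\xi\phi_1\phi_2]/\delta$ and $w'=\mathbb E\phi/\delta-w$. Apply the averaged form of (12) with $\psi_0=\xi$ and with $\psi_0=\phi_0-\xi$, keeping $\phi_1,\phi_2$. Adding the results and using AM–GM gives
$$1-O(\eta)\le w^{1-4\kappa}a^\kappa+(w')^{1-4\kappa}\le(1-8\kappa)w+8\kappa w^{1/2}a^{1/8}+(1-4\kappa)w'+4\kappa.$$
Since $w+w'=1+O(\eta)$, we get $w=O(a^{1/8}+\eta/\kappa)=o(1)$. The second assertion follows from (b). ∎

### 7.2 Quasirandom approximations

This is the step that uses the inverse theorem.

**Lemma 12.** Let $C$ be a sampler with $\dim C\ge m^{1/4}$ with probability $1-O(\tau)$. There are $i$-functions $N_i:C\to[0,1]$, depending on $C$, such that
$$\operatorname{sw}(N_i-\delta_i)<\gamma\qquad\text{and}\qquad\mathbb E|N_i-\phi_i|=o(\delta_i).$$

*Proof.* If $\dim C<m^{1/4}$, take $N_i=\delta_i$. Otherwise, consider random large subspaces $W\subseteq C$ whose random point is $\tau$-close to uniform on $C$. Let $\Delta(C)$ be the supremum of $\mathbb E|\mathbb E_W\phi_i-\delta_i|$ over these. Choosing such a $W$ inside each $C$ gives a sampler, so $\mathbb E\Delta(C)=o(\delta_i)$ by Lemma 11(a).

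Fix $C$. It suffices to find an $i$-function $N:C\to[0,1]$ with $\mathbb E_C|N-\phi_i|\le\Delta(C)+\tau$ and $\operatorname{sw}(N-\delta_i)<\gamma$. Suppose there is none. Lemma 8 gives an $i$-function $u$, built from $K=O(\gamma^{-8})$ phases, and a set $R$ with $|R|\ge m^{1/5}$, such that
$$\mathbb E_C[(N-\delta_i)u]\ge\gamma^4/4 \tag{13}$$
for every $N$ satisfying the $L^1$ bound.

We construct a random $W$ on which $u$ is almost constant. Let $\theta_l\in(\mathbb R/\mathbb Z)^K$ record the change in the arguments of the phases when coordinate $l$ becomes $i$. Put $k=\lceil m^\tau\rceil$, and divide the torus into cubes of side $k^{-2K-2}$. There are $m^{o(1)}$ cubes, because $\tau K^2=o(1)$. So some $R'\subseteq R$ with $|R'|\ge m^{1/6}$ has all its $\theta_l$ in one cube.

By Dirichlet's approximation theorem, there is $1\le q\le k^{2K}$ such that the sum of the $\theta_l$ over any $q$ elements of $R'$ is within $2k^{-2}$ of zero. Let $W$ have $k$ random disjoint $q$-subsets of $R'$ as wildcard sets, and uniformly random symbols elsewhere. Then $W$ is large, and $u$ varies by $O(1/k)=O(\tau)$ on it. Since $kq=m^{o(1)}$, the planting bound shows that a random point $x$ of $W$ is $\tau$-close to uniform on $C$.

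On each $W$, move $\phi_i$ linearly towards $0$ or towards $1$ to obtain $N_W:W\to[0,1]$ of mean $\delta_i$. The $L^1$ cost is $|\mathbb E_W\phi_i-\delta_i|$. Let $N$ be the conditional expectation of $N_W(x)$ given the positions of $i$ in $x$. Since $\phi_i$ and $u$ are $i$-functions,
$$\mathbb E_C|N-\phi_i|\le\Delta(C)+\tau,\qquad\mathbb E_C[(N-\delta_i)u]=\mathbb E[(N_W-\delta_i)u]+O(\tau)=O(\tau).$$
This contradicts (13). ∎

### 7.3 Random bipartitions

Let $C\cong\{0,1,2\}^d$ be a subspace and let $\pi\in\{1,2\}^d$. Let $\mu_\pi$ be the product measure under which $x_l=\pi_l$ with probability $2/3$, and $x_l=0$ otherwise. For uniform $\pi$, the average of $\mu_\pi$ is the uniform measure on $C$.

Under $\mu_\pi$, the set $X$ of ones and the set $Y$ of twos are independent. Below, $a$ and $b$ range over $[0,1]$-valued 1-functions and 2-functions on $C$. For a $0$-function $F$, two applications of Cauchy–Schwarz bound $|\mu_\pi(Fab)|^4$ by the fourth power of the box norm of $F$ across the partition $\pi$. The average of this fourth power is $\operatorname{sw}(F)$. Hence
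$$\mathbb E_\pi\max_{a,b}|\mu_\pi(Fab)|\le\operatorname{sw}(F)^{1/4}. \tag{14}$$

The next lemma transfers Lemma 11 to the measures $\mu_\pi$. Its first step is the familiar sampling argument for the cut norm.

**Lemma 13.** Suppose $d\ge m^{1/4}$. There is a random subspace $W\subseteq C$, large with probability $1-O(\tau)$, whose random point is uniform on $C$, such that for every $H:C\to[-2,2]$,
$$\mathbb E_\pi|\mu_\pi(H)|\le\mathbb E|\mathbb E_WH|+O(\gamma),$$
$$\mathbb E_\pi\max_{a,b}\mu_\pi(Hab)\le\mathbb E\max_{a,b}\mathbb E_W[Hab]+O(\gamma).$$

*Proof.* Write $H=H(X,Y)$, and extend it by zero to intersecting pairs. Let $M=\lceil\gamma^{-2}\rceil$. Given $\pi$, draw independent copies $X_1,\dots,X_M$ of $X$ and $Y_1,\dots,Y_M$ of $Y$. For $S\subseteq[M]$, define
$$a_S(X)=1\Big[\sum_{t\in S}H(X,Y_t)>0\Big],\qquad b_S(Y)=1\Big[\sum_{t\in S}H(X_t,Y)>0\Big].$$
These functions depend on $\pi$ only through the samples.

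Let $a,b$ be $\{0,1\}$-valued maximizers for $\pi$, and let $S=\{t:b(Y_t)=1\}$. The quantity $M^{-1}\sum_{t\in S}H(X,Y_t)$ estimates $\mathbb E_Y[H(X,Y)b(Y)]$ with expected error $O(\gamma)$. So replacing $a$ by $a_S$ loses $O(\gamma)$ in expectation. Repeating the argument on the other side gives
$$\mathbb E_\pi\max_{a,b}\mu_\pi(Hab)\le\mathbb E\max_{S,S'}\mu_\pi(Ha_Sb_{S'})+O(\gamma). \tag{15}$$

Condition on the samples, and let $R_0$ be the set of coordinates lying in none of them. Then $\pi$ is determined off $R_0$ and is uniform on $R_0$.

For any $F$ with $|F|\le2$, consider $G(\pi)=\mu_\pi(F)$ as a function of $\pi_{R_0}$. Write $G=\mathbb E_ZF_Z$, where $Z$ is the random set of zeros and $F_Z(\pi)$ is the resulting value of $F$. The Fourier coefficient $\widehat{F_Z}(J)$ vanishes unless $J\cap Z=\emptyset$. By Cauchy–Schwarz,
$$\widehat G(J)^2\le(2/3)^{|J|}\,\mathbb E_Z\widehat{F_Z}(J)^2.$$
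It follows that $\sum_J|J|\widehat G(J)^2\le4$.

Let $R$ contain each element of $R_0$ independently with probability $4^{-M}\gamma^2$. By (3), $\mathbb E|G-\mathbb E_{\pi_R}G|^2\le4^{1-M}\gamma^2$. Sum this over the $4^M$ functions $F=Ha_Sb_{S'}$. We conclude that $\mu_\pi$ can be replaced by $\mathbb E_{\pi_R}\mu_\pi$ on the right of (15) at cost $O(\gamma)$. Taking $F=H$, the same is true in $\mathbb E|\mu_\pi(H)|$.

Let $W$ leave the coordinates of $R$ free and fix the others according to $\mu_\pi$. Then $\mathbb E_{\pi_R}\mu_\pi$ is the average of the uniform measures on these subspaces, and both inequalities follow by convexity. Finally, $\dim W$ is binomial with mean $12^{-M}\gamma^2d\ge m^{1/5}$. ∎

### 7.4 Finding a line

Choose a random set of $\lceil m^{1/3}\rceil$ coordinates of $V$, and give them independent uniform colours in $\{0,1,2\}$. Fix all other coordinates uniformly at random. Call these choices the *frame*.

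Given the frame, form a random word as follows. Each coloured coordinate independently receives $*$ with probability $1/3$, and its colour otherwise. Let $s_i$ be the part of the word on the coordinates of colour $i$, so that $s_0,s_1,s_2$ are independent. Let $x^{(j)}$ be the point obtained by replacing $*$ by $j$. Then:

- The point $x^{(j)}$ does not depend on $s_j$.
- For $j\ne i$, the value $\phi_i(x^{(j)})$ depends only on $s_i$ and is the same for both choices of $j$. Call it $v_i(s_i)$, and let $\bar v_i$ be its mean.

Let $C_j$ be the subspace in which the coordinates of colour $j$ are set to $j$ and the other coloured coordinates are free. By the planting bound, $C_j$ is a sampler, and it satisfies the hypothesis of Lemma 12. We treat $j=0$; the other cases are symmetric. Given $C_0$, the colouring $\pi$ of its free coordinates is uniform. Given the frame, $x^{(0)}$ has law $\mu_\pi$.

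Take $N_0,N_1,N_2$ from Lemma 12 for $C_0$, and let $\psi_i=\min(\phi_i,N_i)$. Inequality (14) and its symmetric versions show that, in a product of a 0-function, a 1-function and a 2-function with values in $[0,1]$, replacing a factor $N_i$ by $\delta_i$ changes the uniform average by at most $\gamma^{1/4}$. Thus
$$\mathbb E[N_0N_1N_2]=(1+o(1))\delta_0\delta_1\delta_2,\qquad\mathbb E[(N_0-\psi_0)N_1N_2]=o(\delta_0\delta_1\delta_2),$$
and similarly for the other indices. So $\mathbb E[\psi_0\psi_1\psi_2]=(1+o(1))\delta_0\delta_1\delta_2$. By Lemma 11(c), this expectation is also $(1+o(1))\delta$. Therefore
$$\delta=(1+o(1))\,\delta_0\delta_1\delta_2. \tag{16}$$

With probability $1-o(1)$ over the frame, the following four estimates hold. Each follows by Markov's inequality from the results indicated. Note that the subspace of Lemma 13, taken inside $C_0$, is a sampler.

1. $\bar v_i=\mu_\pi(\phi_i)=(1+o(1))\delta_i$ for $i=1,2$. This uses Lemmas 13 and 11(a).
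2. $\mu_\pi(A\psi_0\phi_1\phi_2)=(1+o(1))\beta\delta$. This uses Lemmas 13 and 11(a) for $H=A\phi-\beta\delta$, and Lemma 11(c) for $\xi=\phi_0-\psi_0$.
3. $\mu_\pi((A-\beta')\psi_0\phi_1\phi_2ab)\le e^{-2\ell^7}\beta\delta$ for all $a,b$. This uses Lemmas 13 and 11(b).
4. $|\mu_\pi((N_0-\delta_0)ab)|\le\gamma^{1/8}$ for all $a,b$. This uses (14).

Fix a frame for which these estimates and their analogues for $j=1,2$ all hold. Reweight the law of each $s_i$ by $v_i/\bar v_i$. On the resulting three probability spaces, define
$$g_0(s_1,s_2)=\frac{(A\psi_0)(x^{(0)})}{\beta\delta_0},\qquad\nu_0(s_1,s_2)=\frac{N_0(x^{(0)})}{\delta_0}.$$
Define $g_1,\nu_1$ and $g_2,\nu_2$ symmetrically, using $C_1$ and $C_2$.

We check the hypotheses of Lemma 10. Condition (G1) follows from $\psi_0\le N_0\le1$ and the lower bounds on $\beta$ and $\delta_0$. Estimates 1 and 4 give (G2), since $2\gamma^{1/8}e^{3\ell^9}\le e^{-\ell^{16}}$. Estimates 1 and 2, with (16), give $\mathbb Eg_0=1+o(1)$ and hence (G3). Estimates 1 and 3, with (16), give
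$$\mathbb E[g_0ab]\le(1+20/\ell)\,\mathbb E[\nu_0ab]+2e^{-2\ell^7}.$$
Together with (G2), this gives (G4).

By Lemma 10, $\mathbb E[g_0g_1g_2]\ge1/2$. Undoing the reweighting, we find that all three points $x^{(0)},x^{(1)},x^{(2)}$ lie in $A$ with probability at least
$$\tfrac12\beta^3\prod_i\delta_i\bar v_i\ge e^{-7\ell^9}.$$
The word has no $*$ with probability at most $(2/3)^{m^{1/3}}$, which is smaller. Hence $A$ contains a combinatorial line. ∎

## References

- [BKLM1] A. Bhangale, S. Khot, Y. P. Liu, D. Minzer. *On approximability of satisfiable k-CSPs: VI.* arXiv:2411.15133.
- [BKLM2] A. Bhangale, S. Khot, Y. P. Liu, D. Minzer. *On approximability of satisfiable k-CSPs: VII.* arXiv:2411.15136.
- [BKLM3] A. Bhangale, S. Khot, Y. P. Liu, D. Minzer. *Reasonable bounds for combinatorial lines of length three.* arXiv:2411.15137.
- [DG] I. Dinur, K. Golubev. *Direct sum testing: the general case.* RANDOM 2019.
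- [ER] P. Erdős, R. Rado. *Intersection theorems for systems of sets.* J. London Math. Soc. 35 (1960).
- [FK] H. Furstenberg, Y. Katznelson. *A density version of the Hales–Jewett theorem.* J. Anal. Math. 57 (1991).
- [G] W. T. Gowers. *Decompositions, approximate structure, transference, and the Hahn–Banach theorem.* Bull. London Math. Soc. 42 (2010).
- [HM] A. Harrow, A. Montanaro. *Testing product states, quantum Merlin–Arthur games and tensor optimization.* J. ACM 60 (2013).
- [JLLOS] M. Jaber, Y. P. Liu, S. Lovett, A. Ostuni, M. Sawhney. *Quasipolynomial bounds for the corners theorem.* FOCS 2025.
- [KLM] Z. Kelley, S. Lovett, R. Meka. *Explicit separations between randomized and deterministic number-on-forehead communication.* STOC 2024.
- [KM] Z. Kelley, R. Meka. *Strong bounds for 3-progressions.* FOCS 2023.
- [M] D. Minzer. *The lens of Abelian embeddings.* arXiv:2602.22183.
- [P1] D. H. J. Polymath. *A new proof of the density Hales–Jewett theorem.* Ann. of Math. 175 (2012).
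- [P2] D. H. J. Polymath. *Density Hales–Jewett and Moser numbers.* arXiv:1002.0374.
- [RTTV] O. Reingold, L. Trevisan, M. Tulsiani, S. Vadhan. *Dense subsets of pseudorandom sets.* FOCS 2008.
- [SW] M. Soleimanifar, J. Wright. *Testing matrix product states.* SODA 2022.
- [WYZ] A. Westover, E. Yu, K. Zheng. *New direct sum tests.* arXiv, September 2024.
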